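\documentclass[12pt,a4paper]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage{hyperref}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{notation}[lemma]{Notation}
\newtheorem{property}[lemma]{Property}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\h}{{\mathfrak h}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fu}{{\mathfrak u}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\tD}{\widetilde{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
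\newcommand{\cU}{{\mathcal U}}
\newcommand{\Db}{\mathcal{D}b}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Par}{\operatorname{Par}}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}

\title[Multiplicities for complex tempered spherical varieties]{Equivariant
distributions on complex flag manifolds with application to the
multiplicities of tempered spherical varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a complex reductive group and let $X$ be a homogeneous spherical
variety of $G$ which is affine, or Whittaker induced from an affine one. Assume
that $X$ is tempered. We determine the multiplicity on $X$ of every standard
module of $G$: it is the length of the corresponding fiber of the morphism from
the Langlands parameters of $X$ to those of $G$. This gives the multiplicity of
every generic irreducible representation, the maximal multiplicity over all
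irreducible representations, and a necessary and sufficient condition for the
Gelfand property. In particular, multiplicity one holds whenever the little Weyl
group of $X$ is the whole Weyl group. The proof uses neither a classification
nor an anti-involution.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a connected complex reductive group, $B=TN$ a Borel subgroup, $W$ the
Weyl group and $\cB=G/B$. Fix a homomorphism $SL_2\to G$, possibly trivial, for
which the grading $\g=\bigoplus\g_i$ is even. Let $f\in\g_{-2}$ be the image of
the standard lower triangular nilpotent, and let $U$ be the unipotent group with
Lie algebra $\fu=\bigoplus_{i>0}\g_i$. Let $H_0\subset G$ be a reductive
subgroup, not necessarily connected, which commutes with $SL_2$. Using a
non-degenerate invariant form on $\g$, put
$$H=H_0U,\qquad \eta(h_0\exp x)=(f,x),\qquad \psi=e^{\overline\eta-\eta},\qquad
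X=H\backslash G.$$
Thus $\eta:H\to\C$ is a homomorphism and $\psi$ is a unitary character. The
trivial $SL_2$ gives an arbitrary reductive $H$, with $\psi=1$.

We call the triple $(G,H,\psi)$ \textbf{spherical} if $H$ has finitely many
orbits on $\cB$. Let $S$ be the stabilizer of a point of the open orbit and
$T_X$ its image in $T$. We call a spherical triple \textbf{tempered} if the
identity component of $S$ is a torus. In the language of \cite{SV,BZSV}, this
says that the Arthur $SL_2$ attached to $X$ is trivial.

The continuous characters of a complex torus form a disjoint union of affine
spaces. Let $W_X\subset W$ be the little Weyl group (see \S\ref{ss:triples}) and
put
$$\Par(G)=\Hom(T,\C^\times)/W,\qquad \Par(X)=\Hom(T/T_X,\C^\times)/W_X.$$
The points $\phi\in\Par(G)$ are the Langlands parameters of $G$. Let $I(\phi)$
be the standard module with parameter $\phi$, as a smooth Fr\'echet
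representation, and $\pi(\phi)$ its irreducible quotient. Let $\ell(\phi)$ be
the length of the scheme-theoretic fiber over $\phi$ of the finite morphism
$\Par(X)\to\Par(G)$. Our main result counts continuous equivariant functionals.

\begin{thmA}
Let $(G,H,\psi)$ be a tempered spherical triple. Then for every
$\phi\in\Par(G)$,
$$\dim\Hom_H(I(\phi),\psi)=\ell(\phi).$$
\end{thmA}

For irreducible representations we obtain the following.

\begin{thmB}
Let $(G,H,\psi)$ be a tempered spherical triple.
\begin{enumerate}
\item We have $\dim\Hom_H(\pi(\phi),\psi)\le\ell(\phi)\le[W:W_X]$ for all
$\phi$. The first inequality is an equality if $\pi(\phi)$ is generic.
\item The largest multiplicity of an irreducible representation is
$\max_\phi\ell(\phi)$. It is attained by a tempered representation.
\item Multiplicity one for all irreducible representations is equivalent to
multiplicity one for the unitary ones. It holds if and only if
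$\Par(X)\to\Par(G)$ is a closed embedding.
\end{enumerate}
\end{thmB}

Characters of $H_0$ can be absorbed by enlarging $G$, which gives:

\begin{thmC}
Let $(G,H,\psi)$ be a tempered spherical triple with $W_X=W$, and let $\chi$ be
any continuous character of $H_0$. Then $\Hom_H(I(\phi),\chi\psi)$ is one
dimensional if $\phi$ and $\chi$ agree on $S$, and is zero otherwise. In
particular $\dim\Hom_H(\pi,\chi\psi)\le1$ for every irreducible $\pi$.
\end{thmC}

Archimedean multiplicity one theorems have mostly been proved pair by pair, by
the method of Gelfand and Kazhdan. This is how Aizenbud and Sayag \cite{AS}
treat $(GL_{2n}(\mathbb R),Sp_{2n}(\mathbb R))$, and how the Whittaker, Bessel
and Ginzburg--Rallis models are treated in \cite{Sh,AG2,SZ,JSZ1,JSZ2}. Further
individual models are handled in \cite{Ge2,GMZ}. For complex symmetric pairs,
the program of \cite{AG1} has recently led to a proof of van Dijk's conjecture
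\cite{LXY,Ge1}. For general spherical pairs there are bounds on multiplicities
\cite{KO,AGM}.

Theorem A goes beyond these results in two ways. It is not confined to symmetric
pairs or to a list of models, and it gives the exact multiplicity, also when
that exceeds one. The shape of the answer is the one suggested by the relative
Langlands program \cite{SV,BZSV}. Sakellaridis \cite{Sak} proved a formula of
this kind for unramified $p$-adic representations in general position, and
Prasad \cite{Pr} proposed that multiplicities for Galois pairs are governed by
degrees of a map between spaces of parameters. Theorem A holds at all
parameters, including singular ones and points of reducibility.

We do not treat real forms. Nor does Theorem A cover non-tempered triples, such
as $(GL_{2n},Sp_{2n},1)$. When $H$ is reductive, non-tempered triples have no
generic distinguished representations, by \cite{GS}.

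\subsection{Main ingredients of the proof}

A functional on $I(\phi)$ is a distribution on $\cB$. As in \cite{AS,AGM}, we
study it through the $D$-module defined by its equivariance. For a complex group
the equations split into a holomorphic and an anti-holomorphic system. We solve
the second by the Hermitian duality of Kashiwara, Sabbah and Mochizuki, and the
first by the theorems of Beilinson--Bernstein and Skryabin. Both steps are exact
functors.

We then let $\phi$ vary. Temperedness says that the symbols of the equations cut
out a complete intersection. By exactness, the multiplicity is therefore the
fiber dimension of a Cohen--Macaulay module on the parameter space. We compute
this module at general points. Knop's invariant differential operators, acting
from two sides, then show that it comes from a line bundle on $\Par(X)$.

\subsection{Structure of the paper}

Section \ref{sec:prel} collects the results that we quote and some of their
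consequences. Section \ref{sec:dist} expresses the multiplicity algebraically,
for any spherical triple. Section \ref{sec:formula} evaluates this expression
for tempered triples and proves Theorem A. Section \ref{sec:gelfand} deduces
Theorems B and C and gives examples.

\section{Preliminaries}\label{sec:prel}

\subsection{Standard modules}

Let $\Lambda$ be the lattice of algebraic characters of $T$. Complex conjugation
on $\ft^*=\Lambda\otimes\C$ is taken with respect to $\Lambda$. Positive roots
are those of $B$, and $\rho$ is their half sum. We write a continuous character
of $T$ as $t^\lambda\bar t^\mu$, where $\lambda,\mu\in\ft^*$ and
$$\delta:=\lambda-\mu\in\Lambda.$$
Let $I(\lambda,\mu)$ be the normalized principal series. It is the standard
module when $\operatorname{Re}(\lambda+\mu)$ is in the closed positive chamber.
For a simple root $\alpha$ we have
$I(\lambda,\mu)\cong I(s_\alpha\lambda,s_\alpha\mu)$, unless
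$\langle\lambda,\alpha^\vee\rangle$ and $\langle\mu,\alpha^\vee\rangle$ are
non-zero integers of the same sign. See \cite{Du}.

We call $\lambda$ \textbf{dominant} if $\langle\lambda,\alpha^\vee\rangle$ is
not a negative integer for any $\alpha>0$.

\begin{lemma}\label{representative}
Every $\phi\in\Par(G)$ has a representative $(\lambda,\mu)$ such that $\lambda$
is dominant, the stabilizer $W_\phi$ of $(\lambda,\mu)$ is generated by simple
reflections, and $I(\lambda,\mu)\cong I(\phi)$.
\end{lemma}

\begin{proof}
Choose it so that the values of
$(\operatorname{Re}\lambda,\operatorname{Im}\lambda,\delta)$ on each positive
coroot are lexicographically non-negative. The first two assertions follow. Move
$\operatorname{Re}(\lambda+\mu)$ into the closed positive chamber by a shortest
sequence of simple reflections. Each step corresponds to a root $\beta>0$ with
$\operatorname{Re}\langle\lambda+\mu,\beta^\vee\rangle<0\le
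\operatorname{Re}\langle\lambda,\beta^\vee\rangle$, and so preserves the
isomorphism class.
\end{proof}

\subsection{Spherical triples}\label{ss:triples}

From now on we fix a spherical triple.

\begin{notation}
Let $\cO(\gamma)$, for $\gamma\in\Lambda$, be the line bundle on $\cB$ whose
sections are the functions with $F(gb)=b^\gamma F(g)$.

Let $O\subset\cB$ be an $H$-orbit. The stabilizer of a point of $O$ maps to $T$.
Denote by $\Lambda_O\subset\Lambda$ the lattice of characters trivial on its
image. The \textbf{rank} of $O$ is the rank of $\Lambda_O$. We call $O$
\textbf{relevant} if $\eta$ vanishes on the stabilizer.

Denote the open orbit by $O_0$, and put $\Lambda_X=\Lambda_{O_0}$,
$\fa=\Lambda_X\otimes\C$ and $r=\dim\fa$.
\end{notation}

The characters of $T/T_X$ are the pairs $(\lambda,\mu)\in\fa\times\fa$ with
$\lambda-\mu\in\Lambda_X$.

\begin{lemma}\label{basic}
\begin{enumerate}
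\item For each orbit $O$, some $\cO(\kappa)$ has an $H$-invariant section over
$\overline O$ whose zero set is $\overline O\setminus O$.
\item If the triple is tempered, then $O_0$ is relevant, $\rho\in\fa$, and
$$\dim H+r=\dim\cB+\dim T.$$
\end{enumerate}
\end{lemma}

\begin{proof}
As $H_0$-modules, $\g_i\cong\g_{-i}\cong\g_i^*$. So $H$ lies in the kernel $P'$
of the character $(\det_{\fu})^2$ of the parabolic subgroup with radical $U$.
The variety $G/P'$ is the orbit of a highest weight vector and $P'/H$ is affine.
Hence $X$ is quasi-affine. On the closure of a $B$-orbit in $X$, the ideal of
the boundary is therefore non-zero, and contains a $B$-eigenfunction. This
proves (1).

In the tempered case $\eta(S)=0$, $\dim H=\dim\cB+\dim S$ and
$r=\dim T-\dim S$. The torus $S^0$ has determinant one on $\h$ and on its own
Lie algebra, hence also on the tangent space to $O_0$. So $2\rho$ is trivial on
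$S^0$.
\end{proof}

\begin{definition}
A \textbf{$(\g,H,\eta)$-module} is a $\g$-module with a compatible rational
action of $H$ whose differential is $x\mapsto x-\eta(x)$. Let $\cU$ be the
enveloping algebra of $\g$ and $Z$ its center. Put
$$M=\cU/\cU\{x-\eta(x):x\in\h\}.$$
This is a $(\g,H,\eta)$-module, and $\Hom(M,E)=E^H$ for every such module $E$.
\end{definition}

\begin{proposition}\label{invariants}
The functor $E\mapsto E^H$ on $(\g,H,\eta)$-modules is exact. If $E$ is finitely
generated over $\cU$, then $E^H$ is finitely generated over $Z$.
\end{proposition}

\begin{proof}
The functor of $U$-invariants is exact by Skryabin's theorem \cite[\S6]{GG}, and
$H_0$ is reductive. This gives exactness.

For finiteness we may thus assume that $E$ is induced from $E_0\otimes\eta$,
where $E_0$ is a finite dimensional representation of $H/U$. Put
$\Sigma=f+\h^\perp$. By \cite{GG} we have $\Sigma\cong U\times\Sigma_0$, where
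$\Sigma_0$ is the part of the Slodowy slice orthogonal to $\h_0$. For the
Kazhdan filtration,
$$\operatorname{gr}(E^H)\subset(\C[\Sigma]\otimes E_0)^H
=(\C[\Sigma_0]\otimes E_0)^{H_0}.$$
It suffices to show that the positively graded algebra
$\C[\Sigma]^H=\C[\Sigma_0]^{H_0}$ is finite over $\C[\g]^G$. For this it is
enough that each $p\in\C[\Sigma]^H$ takes finitely many values on the nilpotent
elements of $\Sigma$.

View $p$ as a $G$-invariant function on the twisted cotangent bundle
$G\times^H\Sigma$. The preimage of $\fn$ under the moment map is a finite union
of twisted conormal bundles to $B$-orbits, so it is Lagrangian. The Hamiltonian
vector field of $p$ preserves the moment map, so it is tangent to this
Lagrangian. Hence $p$ is constant on each of its components.
\end{proof}

Put $R=\C[\ft^*]$. We identify $Z$ with $R^W$ so that it acts on
$\cO(\gamma)$ by evaluation at $\gamma+\rho$.

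Assume now that the triple is tempered. We define $W_X$ to be the little Weyl
group \cite{Kn1} of the $G$-variety $\widetilde X=\ker\eta\backslash G$. We need
the following results of Knop.

\begin{property}[\cite{Kn1}; \cite{Kn3}, \S\S2, 6]\label{KnopOrbits}
The group $W_X$ is a subgroup of $W$ which preserves $\Lambda_X$ and acts on
$\fa$ as a reflection group. Every $H$-orbit on $\cB$ has rank at most $r$. The
number of relevant orbits of rank $r$ is $[W:W_X]$.
\end{property}

Knop states the last assertion for the irreducible closed $B$-stable subsets of
$\widetilde X$ of maximal complexity and rank. These correspond to the relevant
orbits of rank $r$, since $\widetilde X\to X$ is a torsor under $\eta(H)$.

\begin{property}[\cite{Kn2}]\label{KnopOperators}
The algebra $A=\C[\fa]^{W_X}$ acts on $M$ by endomorphisms, and $Z$ acts through
the restriction map $R^W\to A$. On a multivalued function over $O_0$ with
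$xF=\eta(x)F$ for $x\in\h$ and with $B$-weight $\lambda-\rho$, the algebra $A$
acts by evaluation at $\lambda$.
\end{property}

Knop realizes $A=\C[\rho+\fa]^{W_X}$ by central invariant differential operators
on $\widetilde X$. They commute with $\eta(H)$ and so act on $M$.

\subsection{$D$-modules on the flag manifold}

Let $\tD$ be the sheaf on $\cB$ of $T$-invariant differential operators on
$G/N$. Its center is $R$. The specialization $\cD_\lambda$ is normalized to act
on $\cO(\lambda-\rho)$ when $\lambda-\rho\in\Lambda$. If $\cF$ is a
$\cD_\mu$-module, then $\cF(\delta)=\cO(\delta)\otimes\cF$ is a
$\cD_{\mu+\delta}$-module.

\begin{property}[\cite{BB1}]\label{BB}
If $\lambda$ is dominant, then $\cD_\lambda$-modules have no higher cohomology.
The same holds for $\tD$-modules localized at the point $\lambda\in\Spec R$. If
moreover $\lambda$ is regular, then $\Gamma$ is an equivalence between
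$\cD_\lambda$-modules and $\g$-modules with infinitesimal character $\lambda$.
\end{property}

The localized assertion has the same proof as the first. That proof splits a
filtration by means of infinitesimal characters which are distinct at $\lambda$,
and these stay comaximal over the local ring.

\begin{property}[\cite{BB2}]\label{intertwining}
Assume that no coroot is integral on $\lambda$. Let $L$ be an irreducible
$\g$-module whose localization at $\lambda$ has support $Y$. Let
$p_\alpha:\cB\to G/P_\alpha$ be the $\mathbb P^1$-fibration of a simple root. If
$p_\alpha$ is generically finite on $Y$, then the localization of $L$ at
$s_\alpha\lambda$ has support $p_\alpha^{-1}p_\alpha(Y)$.
\end{property}

An \textbf{$\eta$-equivariant} $\tD$-module is one with a compatible action of
$H$ whose differential is $x\mapsto x-\eta(x)$. Its global sections form a
$(\g,H,\eta)$-module. The basic example is
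$$\cM=\tD\otimes_{\cU}M,\qquad \cM_\mu=\cD_\mu\otimes_{\cU}M.$$
We add a superscript $-$ when $\eta$ is replaced by $-\eta$.

Let $O$ be a relevant orbit. After a choice of base point, $\eta$ is a function
on $O$, and each $\kappa\in\Lambda_O$ gives an $H$-invariant section
$\sigma^\kappa$ of $\cO(\kappa)|_O$. For $\gamma\in\Lambda$ and $\lambda$ in the
affine space
$$\fa_{O,\gamma}=\rho+\gamma+\Lambda_O\otimes\C$$
we get an $\eta$-equivariant twisted connection
$$\cE_\lambda(O,\gamma)=e^{-\eta}\sigma^{\lambda-\rho-\gamma}\cdot\cO(\gamma)|_O.$$
Up to isomorphism it depends only on $\gamma$ modulo $\Lambda_O$. Every coherent
$\eta$-equivariant connection on $O$ with twist $\lambda$ is a direct sum of
these, and an orbit which is not relevant carries none. The embedding of $O$ is
affine by Lemma \ref{basic}. Denote the $!$- and $*$-direct images of
$\cE_\lambda(O,\gamma)$ by $\Delta_\lambda(O,\gamma)$ and
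$\nabla_\lambda(O,\gamma)$.

\begin{property}\label{standard}
\begin{enumerate}
\item Coherent $\eta$-equivariant $\cD_\lambda$-modules are holonomic. The
classes of the $\Delta_\lambda(O,\gamma)$ span their Grothendieck group.
\item The modules $\Delta_\lambda(O,\gamma)$ and $\nabla_\lambda(O,\gamma)$ have
the same class in this group.
\item For $\lambda$ outside a countable union of proper subvarieties of
$\fa_{O,\gamma}$, these two modules coincide and are simple.
\end{enumerate}
\end{property}

The first assertion holds because there are finitely many orbits. The other two
follow from the lemma on $b$-functions, applied to the section of Lemma
\ref{basic}; see \cite[\S4]{BB3}.

\subsection{Hermitian duality}

Let $\Db$ be the sheaf of distributions on a complex manifold. For a $\cD$-module
$\cF$ put $C\cF=\mathcal{H}om_{\overline{\cD}}(\overline{\cF},\Db)$. This is
again a $\cD$-module.

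\begin{theorem}[\cite{Ka}, \cite{Mo}, \cite{Sa}, Chapter 12]\label{hermitian}
The functor $C$ is an exact anti-equivalence of the category of holonomic
analytic $\cD$-modules with itself.
\end{theorem}

Kashiwara proved this for regular modules, which is the case needed when
$\psi=1$. The statement is local, so it applies to twisted $\cD$-modules too.

\section{Equivariant distributions on the flag manifold}\label{sec:dist}

In this section the triple is spherical, but need not be tempered.

\begin{theorem}\label{comparison}
If $\lambda$ is dominant, then
$$\dim\Hom_H(I(\lambda,\mu),\psi)=\dim\Gamma\big(\cM^-_{\bar\mu}(\delta)\big)^H.$$
\end{theorem}

Let $\Db_{\lambda,\mu}$ be the sheaf on $\cB$ of generalized functions with
$F(gb)=b^{\lambda-\rho}\bar b^{\mu-\rho}F(g)$. Its global sections form the dual
of $I(\lambda,\mu)$. It is a module over
$\cD_\lambda\otimes\overline{\cD_{\bar\mu}}$. We let $H$ act on it by
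$$(h*F)(g)=\psi(h)F(h^{-1}g).$$
The invariants are exactly $\Hom_H(I(\lambda,\mu),\psi)$.

Define $C$ by means of $\Db_{\lambda,\mu}$. It takes holonomic
$\cD_{\bar\mu}$-modules to holonomic analytic $\cD_\lambda$-modules. If $\cF$ is
$(-\eta)$-equivariant, then $H$ acts on $\Gamma(C\cF)$. The anti-holomorphic
terms in the differential of this action cancel, and what remains is
$x\mapsto x-\eta(x)$. Evaluation at the generator of $\cM^-_{\bar\mu}$ gives
\begin{equation}\label{eq:solutions}
\Hom_H(I(\lambda,\mu),\psi)=\Gamma(C\cM^-_{\bar\mu})^H.
\end{equation}

The theorem will follow from three lemmas.

\begin{lemma}\label{dualstandard}
The module $C\Delta^-_{\bar\mu}(O,\gamma)$ is $H$-equivariantly isomorphic to
the analytification of $\nabla_\lambda(O,\gamma+\delta)$.
\end{lemma}

\begin{proof}
Put $\Delta'=\Delta^-_{\bar\mu}(O,\gamma)$ and
$\Delta=\Delta_\lambda(O,\gamma+\delta)$. Multiply a section of
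$\cE_\lambda(O,\gamma+\delta)$ by the conjugate of a section of
$\cE^-_{\bar\mu}(O,\gamma)$. The non-algebraic factor of the product is
$$e^{\overline\eta-\eta}\,|\sigma|^{2(\mu-\rho-\gamma)},$$
which is single-valued and has moderate growth. Integration along $O$ thus gives
a perfect $H$-invariant pairing of $\Delta$ with $\overline{\Delta'}$ away from
the boundary of $O$.

Let $a$ be a local equation of the boundary. For large $k$, the $!$-extension of
a module with generators $e$ is the fiber at $s=0$ of $\cD[s]a^{s+k}e$. The
integrals pairing the generators $a^{s+k}e$ converge near $s=0$. So the pairing
extends locally to a morphism $\Delta\to C\Delta'$. The extension is unique,
since $\Delta$ has no quotient supported on the boundary. Hence it is globally
defined and equivariant.

The module $\Delta'$ is initial among the holonomic modules which map to it
isomorphically off the boundary. By Theorem \ref{hermitian}, $C\Delta'$ has the
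dual property, that is, $a$ acts invertibly on it. Therefore $C\Delta'$ is the
localization of $\Delta$ along the boundary, which is
$\nabla_\lambda(O,\gamma+\delta)$.
\end{proof}

\begin{lemma}\label{exactness}
If $\lambda$ is dominant, the functor $\cF\mapsto\Gamma(C\cF)^H$ is exact on
coherent $(-\eta)$-equivariant $\cD_{\bar\mu}$-modules.
\end{lemma}

\begin{proof}
By Theorem \ref{hermitian} and Lemma \ref{dualstandard}, $C\cF$ has a finite
filtration whose factors are subquotients of modules
$\nabla_\lambda(O,\gamma)$. These inherit global good filtrations, so they are
algebraic by GAGA. By Property \ref{BB} they have no higher cohomology. Thus
$\cF\mapsto\Gamma(C\cF)$ is exact.

The same filtration shows that $\h$ acts locally finitely on $\Gamma(C\cF)$, and
that the operators $x-\eta(x)$, $x\in\fu$, act locally nilpotently. Holomorphic
finite dimensional representations of $H_0$ are algebraic, so the action of $H$
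is rational. Now apply Proposition \ref{invariants}.
\end{proof}

\begin{lemma}\label{constancy}
The dimension of $\Gamma(\nabla_\lambda(O,\gamma))^H$ is the same for all
dominant $\lambda\in\fa_{O,\gamma}$. It does not change when $\eta$ is replaced
by $-\eta$.
\end{lemma}

\begin{proof}
The modules $\nabla_\lambda(O,\gamma)$ are the fibers of a module $\nabla$ which
is flat over $R'=\C[\fa_{O,\gamma}]$. Put $E=\Gamma(\nabla)^H$ and filter it by
the order of derivatives transversal to $O$. Each factor embeds into the tensor
product of $R'$ with the invariant sections of a homogeneous vector bundle on
$O$. So each factor is finitely generated and torsion free. The rank of $E$ is
finite, because over the fraction field $E$ consists of morphisms between two
holonomic modules. Hence $E$ is finitely generated.

By Property \ref{BB} and Proposition \ref{invariants}, $E$ is flat at every
dominant $\lambda$, with fiber $\Gamma(\nabla_\lambda(O,\gamma))^H$. The
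dimension of this fiber is therefore the rank of $E$.

The diagonal torus of $SL_2$ normalizes $H$ and rescales $\eta$ by arbitrary
non-zero scalars. It is connected, so it preserves $O$. This gives the second
assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{comparison}]
By \eqref{eq:solutions} it suffices to show that
$$\dim\Gamma(C\cF)^H=\dim\Gamma(\cF(\delta))^H$$
for every coherent $(-\eta)$-equivariant $\cD_{\bar\mu}$-module $\cF$. The left
side is additive by Lemma \ref{exactness}. The right side is additive because
$\bar\mu+\delta=\bar\lambda$ is dominant. So we may take
$\cF=\Delta^-_{\bar\mu}(O,\gamma)$. By Lemma \ref{dualstandard} and Property
\ref{standard}(2), the two sides are then the dimensions of
$$\Gamma(\nabla_\lambda(O,\gamma+\delta))^H\quad\text{and}\quad
\Gamma(\nabla^-_{\bar\lambda}(O,\gamma+\delta))^H.$$
These agree by Lemma \ref{constancy}.
\end{proof}

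\section{The multiplicity formula}\label{sec:formula}

From here on the triple is tempered.

\begin{theorem}\label{algebraic}
Let $\phi=(\lambda,\mu)$, where $\lambda$ is dominant and $W_\phi$ is generated
by simple reflections. Then $\dim\Gamma(\cM_\mu(\delta))^H=\ell(\phi)$.
\end{theorem}

\begin{proof}[Deduction of Theorem A]
Choose $(\lambda,\mu)$ as in Lemma \ref{representative} and apply Theorem
\ref{comparison}. Then apply Theorem \ref{algebraic} to $-\eta$ and
$(\bar\lambda,\bar\mu)$. The morphism $\Par(X)\to\Par(G)$ is defined over $\Q$
and is the same for $\pm\eta$, so the result is $\ell(\phi)$.
\end{proof}

In the rest of this section we prove Theorem \ref{algebraic}. We fix $\delta$
and use $\nu\in\ft^*$ as the coordinate on the set of characters
$(\nu+\delta,\nu)$.

\subsection{A Cohen--Macaulay module}

\begin{notation}
Put
$$J=\Gamma(\cO(\delta)\otimes\tD),\qquad Q=(J\otimes_{\cU}M)^H=\Hom(M,J\otimes_{\cU}M).$$
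The algebra $R$ acts on $Q$ through $\tD$, and $A$ acts through each of the two
copies of $M$. This makes $Q$ a module over $R\otimes A\otimes A$.
\end{notation}

Let $\widetilde\g$ be the variety of pairs $(x,\xi)\in\cB\times\g^*$ such that
$\xi$ vanishes on the nilradical of the Borel subalgebra of $x$. Then
$\operatorname{gr}\tD=\cO_{\widetilde\g}$. Since $\widetilde\g\to\g^*$ is
proper, $J$ is finitely generated as a left $\cU$-module. By Proposition
\ref{invariants}, $Q$ is finitely generated over $R$. By Property
\ref{KnopOperators} it is supported on $W\fa$.

Suppose that $\nu+\delta$ is dominant. By Property \ref{BB}, the modules $Q$ and
$\Gamma(\cM(\delta))^H$ have the same localization at $\nu$, and
\begin{equation}\label{eq:fiber}
Q\otimes_R\C_\nu=\Gamma(\cM_\nu(\delta))^H.
\end{equation}

\begin{proposition}\label{CM}
The localization of $Q$ at $\mu$ is either zero or Cohen--Macaulay of
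dimension $r$.
\end{proposition}

\begin{proof}
By Property \ref{KnopOrbits} we can choose $y_1,\dots,y_r\in\ft$ which have no
common zero other than $0$ on any of the spaces $\Lambda_O\otimes\C$. Consider
the common zeros in $\widetilde\g$ of the $y_i$ and of a basis of $\h$. If
$x\in O$ and $\xi$ vanishes on $\h$, then the image of $(x,\xi)$ in $\ft^*$ lies
in $\Lambda_O\otimes\C$. At a common zero this image is therefore $0$. So the
zero set is the union of the conormal bundles to the orbits, and has dimension
$\dim\cB$.

Its codimension in the smooth variety $\widetilde\g$ is $\dim\cB+\dim T$. By
Lemma \ref{basic} this is the number of equations. So the Koszul complex of
these homogeneous equations is a resolution, and so is that of $\h$ alone.

Let $\h\oplus\C^r$ act on $\tD$ by right multiplication by $x-\eta(x)$ and
$y_i-y_i(\mu)$. The two Koszul complexes are the associated graded complexes of
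the Chevalley--Eilenberg complexes of $\h\oplus\C^r$ and of $\h$. Hence these
are resolutions as well. It follows that the Koszul complex of the elements
$y_i-y_i(\mu)$ on $\cM$ is a resolution.

Localize at $\mu$ and apply the exact functor
$\cF\mapsto\Gamma(\cF(\delta))^H$. We find that $Q$ has depth at least $r$ at
$\mu$. Its support has dimension at most $r$.
\end{proof}

\begin{lemma}\label{descent}
Put $R_0=R^{W_\phi}$. There is an $R_0\otimes A\otimes A$-module $Q_0$ such that
$Q=Q_0\otimes_{R_0}R$.
\end{lemma}

\begin{proof}
Let $P=LU_P$ be the standard parabolic subgroup with Weyl group $W_\phi$, and
let $p:\cB\to G/P$ be the projection. Let $\tD_P$ be the sheaf of $L$-invariant
differential operators on $G/U_P$. The global sections of $\tD$ on the flag
manifold of $L$ are $\cU(\mathfrak l)\otimes_{R_0}R$ by \cite{BB1}. Hence
$p_*\tD=\tD_P\otimes_{R_0}R$. Since $W_\phi$ fixes $\delta$, the bundle
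$\cO(\delta)$ comes from $G/P$. So $J=J_0\otimes_{R_0}R$, where
$J_0=\Gamma(\cO(\delta)\otimes\tD_P)$. Take $Q_0=(J_0\otimes_{\cU}M)^H$, and
note that $R$ is free over $R_0$.
\end{proof}

\subsection{Parameters in general position}

\begin{definition}
We call $\nu\in\fa$, and each of its $W$-conjugates, \textbf{general} if
\begin{enumerate}
\item $\langle\nu,v\rangle\notin\Q$ for every cocharacter $v$ which is not
orthogonal to $\fa$;
\item $\Delta_{\nu'}(O_0,\gamma)=\nabla_{\nu'}(O_0,\gamma)$ for all
$\nu'\in W\nu+\Lambda$ and $\gamma\in\Lambda$ for which these are defined.
\end{enumerate}
\end{definition}

By (1), every rational affine subspace containing $\nu$ contains $\fa$. Together
with Property \ref{standard}(3), this shows that general points are Zariski
dense in $\fa$. It also shows that only orbits of rank $r$ carry connections at
the points of $W\nu+\Lambda$. Since $\rho\in\fa$, no coroot is integral on
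$\nu$, and $w\nu-\nu\in\Lambda$ only for $w=1$.

\begin{proposition}\label{general}
Let $\nu$ be general. Then $\Gamma(\cM_\nu(\delta))^H$ is a direct sum of lines
indexed by
$$W_X\backslash\{w\in W: w\nu\in\fa,\ w\delta\in\Lambda_X\}.$$
On the line of $w$, the algebra $A\otimes A$ acts by evaluation at
$(w(\nu+\delta),w\nu)$.
\end{proposition}

\begin{proof}
Put $L(\nu',\gamma)=\Gamma(\nabla_{\nu'}(O_0,\gamma))$. Its space of
$H$-invariants is that of $\Gamma(O_0,\cO(\gamma))$. This is a line if
$\gamma\in\Lambda_X$, and is zero otherwise. By Property \ref{KnopOperators},
$A$ acts on the line by evaluation at $\nu'$.

\emph{Step 1.} Let $L$ be a simple $(\g,H,\eta)$-module with infinitesimal
character $\nu$. Its localization at $w\nu$ is supported on the closure of a
relevant orbit $O_w$ of rank $r$. If an orbit is not open, then some $p_\alpha$
is generically finite on it. Applying Property \ref{intertwining} repeatedly, we
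find for each orbit $O$ an element $x_O\in W$, depending only on $O$, such that
$$O_w=O\quad\Longrightarrow\quad O_{x_Ow}=O_0.$$
In particular $L\cong L(w\nu,\gamma)$ for some $w$ and $\gamma$. This module is
a $!$-extension from the open orbit, so it is projective among
$(\g,H,\eta)$-modules with infinitesimal character $\nu$. Hence the finitely
generated such modules are semisimple.

\emph{Step 2.} For general $\nu'\in\fa$, we claim that the set
$$W'=\{w\in W:w\nu'\in\fa,\ L(w\nu',0)\cong L(\nu',0)\}$$
equals $W_X$. The action of $A$ on invariants gives $W'\subset W_X$. Apply Step
1 to $L(\nu',0)$. This module has invariants, so $O_w=O$ implies $x_Ow\in W'$.
Each fiber of the map $w\mapsto O_w$ thus has at most $|W'|$ elements. By
Property \ref{KnopOrbits} we get $|W|\le|W'|\,[W:W_X]$, which proves the claim.

Since $\Hom(M,L)=L^H$, the first two steps give
$$\Gamma(\cM_\nu)=\bigoplus_{w\in W_X\backslash\{w:\,w\nu\in\fa\}}L(w\nu,0).$$
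Here $A$ acts on the summand of $w$ by evaluation at $w\nu$.

\emph{Step 3.} There is a finite dimensional $G$-module $V$ such that
$V\otimes\cO$ is filtered by the $\cO(\gamma)$, where $\gamma$ runs over a
$W$-invariant multiset containing $\delta$ once. We have
$\nu+\gamma\in W(\nu+\delta)$ only for $\gamma=\delta$. So localizing $L$ at
$w\nu$, twisting by $w\delta$ and taking sections gives the primary component of
$V\otimes L$ at $\nu+\delta$, whatever $w$ is. Consequently
$$\Gamma(\cM_\nu(\delta))=\bigoplus_w L(w(\nu+\delta),w\delta),$$
with $w$ as in Step 2. It remains to take invariants.
\end{proof}

\subsection{The parameters of $X$}

The components of $\Par(X)$ are quotients of $\fa$ by stabilizers in $W_X$ of
elements of $\Lambda_X$. These stabilizers are reflection groups. So $\Par(X)$
is smooth of dimension $r$. Let $\Par_\delta(X)$ be the union of the finitely
many components which correspond to elements of $W\delta\cap\Lambda_X$.

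\begin{lemma}\label{codimtwo}
The finite morphism $\Par_\delta(X)\to\fa/W_X\times\fa/W_X$ is a closed
embedding over the complement of a closed subset of dimension at most $r-2$.
\end{lemma}

\begin{proof}
Two points with the same image can be written as $(a,b_1)$ and $(a,b_2)$, where
$b_2=wb_1$ for some $w\in W_X$. Put $\delta_i=a-b_i\in W\delta$. Then
$$(1-w)a=\delta_2-w\delta_1.$$
There are finitely many triples $(w,\delta_1,\delta_2)$. So outside codimension
two, $w$ is either the identity or a reflection of $\fa$.

If $w$ is a reflection, then $\delta_2-\delta_1=(1-w)b_1$ is proportional to its
root. As $\delta_1$ and $\delta_2$ have the same length, either
$\delta_2=\delta_1$ or $\delta_2=w\delta_1$. In the first case $b_1=b_2$. In the
second case $wa=a$. In all cases the two points of $\Par(X)$ coincide.

It remains to check that the morphism is unramified outside codimension two. If
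$a$ or $b$ has trivial stabilizer in $W_X$, then one of the two projections is
\'etale at $(a,b)$. Otherwise, outside codimension two, $a$ and $b$ lie on the
same reflection hyperplane and on no other. Then $a$ and $(a,b)$ have the same
stabilizer, and the first projection is \'etale.
\end{proof}

\subsection{Proof of Theorem \ref{algebraic}}

Replace $R_0$ and $Q_0$ by their localizations at the image of $\mu$. The point
$\mu$ is the only point of $\ft^*$ over this image. By Proposition \ref{CM} and
Lemma \ref{descent}, $Q_0$ is zero or Cohen--Macaulay of dimension $r$. By
\eqref{eq:fiber}, we must show that its closed fiber has dimension $\ell(\phi)$.

The morphism $\ft^*/W_\phi\to\Par(G)$ is \'etale at $\mu$. Define an algebra
$\Omega$ by
$$\Spec\Omega=\Par(X)\times_{\Par(G)}\Spec R_0.$$
Then $\Omega$ is finite over $R_0$, and its closed fiber has dimension
$\ell(\phi)$. If it is non-zero, it is a regular semi-local ring of pure
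dimension $r$. Let $\Omega'$ be the image of $R_0\otimes A\otimes A$ in
$\Omega$. By Lemma \ref{codimtwo}, the support of $\Omega/\Omega'$ has dimension
at most $r-2$.

We first compare $Q_0$ and $\Omega$ generically. Through the second copy of $A$,
the module $Q$ lives on $\Spec(R\otimes_ZA)$. Over the regular part of $\ft^*$
this scheme is reduced. It is the disjoint union of open parts of the spaces
$w^{-1}\fa$, for $w\in W_X\backslash W$. By Proposition \ref{general}, $Q$ has
generic rank one on the sheets with $w\delta\in\Lambda_X$, and generic rank zero
on the others. On such a sheet the first copy of $A$ acts through
$\nu\mapsto w(\nu+\delta)$. The functions on $\Par(X)\times_{\Par(G)}\ft^*$ have
exactly the same description.

So $Q_0$ and $\Omega$ are isomorphic, as modules over $R_0\otimes A\otimes A$,
at all primes of $R_0$ of dimension $r$. Every associated prime of $Q_0$ has
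dimension $r$. Hence $Q_0$ is a torsion free $\Omega'$-module of rank one. In
particular it vanishes if $\Omega$ does.

Since $Q_0$ has depth $r$, we have
$\operatorname{Ext}^i_{\Omega'}(\Omega/\Omega',Q_0)=0$ for $i=0,1$. Therefore
$Q_0=\Hom_{\Omega'}(\Omega,Q_0)$ is a module over $\Omega$. A maximal
Cohen--Macaulay module of rank one over a regular semi-local ring is free. Thus
$Q_0\cong\Omega$. This proves Theorem \ref{algebraic}, and with it Theorem A.
\qed

\section{The Gelfand property}\label{sec:gelfand}

\subsection{Proof of Theorem B}

A functional on $\pi(\phi)$ gives one on $I(\phi)$, and $\pi(\phi)=I(\phi)$ when
$\pi(\phi)$ is generic. The scheme $\Par(X)$ is closed in
$\Hom(T,\C^\times)/W_X$. The latter is Cohen--Macaulay and finite over the
smooth scheme $\Par(G)$, hence flat of degree $[W:W_X]$. So
$\ell(\phi)\le[W:W_X]$, and (1) follows from Theorem A.

Fix $\delta$ and use $\lambda+\mu$ as the coordinate. The function $\ell$ is
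upper semi-continuous, and is invariant under dilations of this coordinate. It
is therefore maximal at $\lambda+\mu=0$. There the character of $T$ is unitary,
so $I(\phi)$ is irreducible and tempered \cite{Du}. This proves (2).

A finite morphism is a closed embedding exactly when its fibers have length at
most one. So (3) follows from (2). \qed

\subsection{Proof of Theorem C}

Embed the abelianization of $H_0$ in a torus $T'$, and extend $\chi$ to a
continuous character $\chi'$ of $T'$. Embed $H$ diagonally in $G\times T'$. Then
$$\Hom_H(I(\phi),\chi\psi)=\Hom_H(I(\phi)\boxtimes\chi'^{-1},\psi).$$
The flag manifold, the orbits and their stabilizers are unchanged, and all ranks
increase by $\dim T'$. So the new triple is tempered. By Property
\ref{KnopOrbits} its little Weyl group is again $W$.

The characters of $T\times T'$ which are trivial on $S$ thus form a closed
$W$-stable subscheme. Its quotient by $W$ is closed in $\Par(G\times T')$. Now
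apply Theorem A. \qed

\subsection{Examples}

\begin{enumerate}
\item Theorem C applies to the Bessel models of general linear and orthogonal
groups, and to the complex forms of all the strongly tempered varieties of
\cite{WZ}. These include $(GL_4\times GL_2,GL_2\times GL_2)$, the
Ginzburg--Rallis model, and the Whittaker induced models for $GSp_{10}$,
$GSO_{12}$ and $E_7$. In each case every standard module which satisfies the
condition on $S$ has multiplicity exactly one.

\item For the Shalika subgroup of $GL_{2n}$, the space $\Par(X)$ consists of the
multisets $\{\chi_1^{\pm1},\dots,\chi_n^{\pm1}\}$ of characters of $\C^\times$,
and it embeds in $\Par(G)$. So a standard module has a Shalika functional if and
only if its parameter is symplectic, and the functional is then unique up to a
scalar.

\item For $(GL_{2n+1},Sp_{2n},1)$ the group $S$ is trivial and $W_X$ is the
product of the symmetric groups on $n$ and $n+1$ letters. Here
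$\Par(X)\to\Par(G)$ is flat. Hence for every $\phi$,
$$\dim\Hom_{Sp_{2n}(\C)}(I(\phi),\C)=\binom{2n+1}{n}.$$
\end{enumerate}

\end{document}
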